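\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\renewcommand{\subset}{\subseteq}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\hf}{\mathsf{HF}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}

\title{An optimal bandwidth theorem for hypergraphs}
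\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lang and Sanhueza-Matamala showed that a $k$-uniform hypergraph on $n$ vertices with a robust Hamilton framework contains all spanning blow-ups of a tight cycle with clusters of size at most $(\log\log n)^c$. They conjectured that polylogarithmic clusters can be allowed. We prove this for clusters of size $c(\log n)^{1/(k-1)}$, which is best possible up to the constant.

This is one end of a sharp trade-off. A spanning subgraph of a blow-up in which every vertex has at most $D$ neighbours can be embedded for clusters of size up to $\exp(-O(D^{k-1}))\,n$. The other end extends the Bandwidth Theorem of Böttcher, Schacht and Taraz, with its linear bandwidth, to hypergraphs. The results also hold for powers of cycles, and for degenerate hypergraphs with small separators and polynomial maximum degree.
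\end{abstract}

\subjclass[2020]{05C35 (primary), 05C45, 05C65 (secondary)}
\keywords{Bandwidth, blow-ups, Hamilton cycles, hypergraphs}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{blow-up} of a $k$-uniform hypergraph (or \emph{$k$-graph}) $F$ has one cluster of vertices for each vertex of $F$, and a complete $k$-partite $k$-graph for each edge. When $F$ is fixed, the size of the blow-ups that come with $F$ is understood. A positive density of copies of $F$ in an $n$-vertex host forces a blow-up with clusters of size $\Omega((\log n)^{1/(k-1)})$, and random hosts have no larger ones. This is due to Erdős~\cite{Erd64} for a single edge, to Nikiforov~\cite{Nik08} for graphs and to Mubayi~\cite{Mub26} in general. We show that the same cluster size can be reached when the blow-up has to span the host.

For $2\le k\le t$, let $C^{k,t}_L$ be the \emph{$(t-k+1)$st power of a tight cycle} of order $L$. Its vertex set is $\mathbb Z_L$, and its edges are the $k$-sets that lie within $t$ consecutive vertices. We write $\delta_d(G)$ for the least number of edges of $G$ that contain a given $d$-set. Lang and Sanhueza-Matamala~\cite{LS24} introduced a threshold $\delta_d^{\hf}(k,t)$, recalled in \S\ref{sec:frameworks}, which they conjectured to be the minimum $d$-degree threshold for a spanning copy of $C_n^{k,t}$. Their Hypergraph Bandwidth Theorem says that above this threshold one finds every spanning blow-up of $C^{k,t}_L$ with clusters of size at most $(\log\log n)^c$. They also conjectured that this bound can be raised to a power of $\log n$~\cite[\S12]{LS24}. We prove the latter conjecture with the best possible exponent.

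\begin{theorem}[Spanning blow-ups]\label{thm:blowup}
For all $1\le d<k\le t$ and $\eps>0$, there are $c>0$ and $n_0$ such that the following holds. Let $G$ be a $k$-graph on $n\ge n_0$ vertices with
\begin{equation}\label{eq:degree}
\delta_d(G)\ge\big(\delta_d^{\hf}(k,t)+\eps\big)\tbinom{n-d}{k-d}.
\end{equation}
Then, for all $L$, the $k$-graph $G$ contains every $n$-vertex blow-up of $C_L^{k,t}$ whose clusters have size at most $c(\log n)^{1/(k-1)}$.
\end{theorem}

The original Bandwidth Theorem of Böttcher, Schacht and Taraz~\cite{BST09} concerns a different regime. There the clusters have linear size, and only a bounded-degree subgraph of the blow-up is embedded. Our second result covers both regimes, and everything between them, in all uniformities. Two vertices are \emph{neighbours} if they lie in a common edge.

\begin{theorem}[Optimal Bandwidth Theorem]\label{thm:tradeoff}
For all $1\le d<k\le t$ and $\eps>0$, there are $C$ and $n_0$ such that the following holds for all $n\ge n_0$ and all positive integers $D$ and $L$. Let $G$ be an $n$-vertex $k$-graph satisfying~\eqref{eq:degree}. Let $H$ be a subgraph of an $n$-vertex blow-up of $C_L^{k,t}$ whose clusters have size at most
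\[
\exp(-CD^{k-1})\,n .
\]
If every vertex of $H$ has at most $D$ neighbours, then $H\subset G$.
\end{theorem}

Let us summarise the further outcomes.
\begin{itemize}
\item Both theorems are sharp up to the values of $c$ and $C$, even for hosts of minimum codegree $(1-\eps)n$. For Theorem~\ref{thm:tradeoff} this holds throughout the range of $D$ (Proposition~\ref{pro:sharp}).
\item The degree condition can be replaced by the existence of a robust Hamilton framework (Theorem~\ref{thm:main}). This is the generality in which the conjecture was posed.
\item The parameter $D$ may be taken to be the degeneracy, at the cost of a factor that is polynomial in the maximum degree. For $t$-partite guests, small separators can replace the cyclic structure.
\end{itemize}

\subsection*{Organisation of the paper}
In \S\ref{sec:background} we compare these statements with earlier work. The general theorem is stated in \S\ref{sec:frameworks}, and its consequences are derived in \S\ref{sec:applications}. In \S\ref{sec:main} we prove it subject to four propositions, which are established in \S\S\ref{sec:hubs}--\ref{sec:packing}. We close with open problems in \S\ref{sec:conclusion}.

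\section{Background and applications}\label{sec:background}

\subsection*{Graphs}
We have $\delta_1^{\hf}(2,t)\le 1-1/t$ by \cite[Theorem~2.10]{LS24}. So for $k=2$ and constant $D$, Theorem~\ref{thm:tradeoff} recovers the Bandwidth Theorem~\cite{BST09}, which was extended to graphs with Hamilton frameworks in~\cite{LS23}.

Several results allow the degrees of the guest to grow. Böttcher, Taraz and Würfl~\cite{BTW16} treated guests of bounded arrangeability. Lee~\cite{Lee15} treated almost spanning guests of bounded degeneracy and bandwidth $n^{1-\eps}$. Lang and Sanhueza-Matamala~\cite{LS26} found spanning blow-ups of cycles whose clusters have roughly equal logarithmic size, and Wang and Wei~\cite{WW26} did the same for powers of cycles. Theorem~\ref{thm:blowup} implies the last two results and lets us prescribe the size of each cluster. It was asked in~\cite{LS26} whether sublinear clusters are possible under a suitable condition on the maximum degree. Theorem~\ref{thm:tradeoff} gives the answer: for maximum degree $D$, the right cluster size is $e^{-\Theta(D)}n$.

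\subsection*{Hypergraphs}
For $k\ge3$, the best bound on the cluster sizes that we are aware of is the bound $(\log\log n)^c$ of~\cite{LS24}. By \cite[Theorem~2.8]{LS24}, the threshold $\delta_d^{\hf}(k,k)$ equals $1/2$, $5/9$ and $5/8$ for $k-d=1$, $2$ and $3$, respectively. These are also the thresholds for tight Hamilton cycles. In these cases our results are therefore tight in the degree condition as well as in the order of the cluster size.

Under codegree conditions, Pavez-Signé, Sanhueza-Matamala and Stein embedded spanning tight trees of bounded degree~\cite{PSS24}, and also guests of bounded treewidth in which every vertex lies in a bounded number of bags~\cite{PSS23}.

\subsection*{Applications}
The \emph{shadow graph} of a $k$-graph $H$ joins all pairs of neighbours. We call $H$ \emph{$t$-partite} if its shadow graph is $t$-colourable. The following consequence of our general theorem applies, with $t=k$, to all tight trees of small polynomial maximum degree.

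\begin{corollary}[Treewidth]\label{cor:treewidth}
For all $1\le d<k\le t$ and $\eps>0$, there are $c>0$ and $n_0$ such that every $k$-graph on $n\ge n_0$ vertices satisfying~\eqref{eq:degree} contains every $t$-partite $n$-vertex $k$-graph whose shadow graph has maximum degree at most $n^c$ and treewidth at most $c(\log n)^{1/(k-1)}$.
\end{corollary}

The next statement shows that Theorems~\ref{thm:blowup} and~\ref{thm:tradeoff} cannot be improved. For the latter, one pads the $k$-graph $H$ with isolated vertices.

\begin{proposition}[Sharpness]\label{pro:sharp}
For all $k\ge2$ and $0<\eps<1$, there are $c>0$, $D_0$ and $n_0$ such that the following holds for $n\ge n_0$.
\begin{enumerate}[\upshape(i)]
\item Some $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge(1-\eps)n$ contains no blow-up of an edge with clusters of size at least $c^{-1}(\log n)^{1/(k-1)}$.
\item If $D_0\le D\le(\log n)^{1/(k-1)}$, then there are an $n$-vertex $k$-graph $G$ with $\delta_{k-1}(G)\ge(1-\eps)n$ and a $k$-partite $k$-graph $H\not\subset G$ with parts of size at most $\exp(-cD^{k-1})\,n$, in which every vertex has at most $D$ neighbours.
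\end{enumerate}
\end{proposition}

\section{Frameworks and narrow guests}\label{sec:frameworks}

\subsection{Hosts}
We recall the setting of~\cite{LS24}. The \emph{clique graph} $K_t(G)$ of a $k$-graph $G$ is the $t$-graph on $V(G)$ whose edges are the $t$-cliques of $G$.

Let $K$ be a $t$-graph. It is \emph{connected} if it has no isolated vertices and any two edges are linked by a sequence of edges in which consecutive members share $t-1$ vertices. A \emph{tight component} is a maximal connected subgraph. A \emph{walk} is a sequence of vertices in which any $t$ consecutive entries form an edge. A \emph{closed walk} is a cyclic sequence with this property, and the \emph{order} is the number of entries. A \emph{fractional matching} is a non-negative weighting of the edges with total weight at most $1$ at every vertex. Its \emph{size} is the sum of all weights, and it is \emph{perfect} if the size is $|V(K)|/t$.

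\begin{definition}[Hamilton framework~\cite{LS24}]
A family $\sP$ of $s$-vertex $t$-graphs admits a \emph{Hamilton framework} if each $K\in\sP$ can be assigned a spanning subgraph $F(K)$ so that
\begin{enumerate}[(F1)]
\item $F(K)$ is a tight component of $K$,
\item $F(K)$ has a perfect fractional matching,
\item $F(K)$ has a closed walk of order $1\bmod t$, and
\item $F(K)\cup F(K')$ is connected if $K,K'\in\sP$ arise from one $(s+1)$-vertex $t$-graph by deleting different vertices.
\end{enumerate}
\end{definition}

The threshold $\delta_d^{\hf}(k,t)$ is the infimum of all $\delta\in[0,1]$ with the following property. For every $\eps>0$ and all large $s$, the clique graphs of the $s$-vertex $k$-graphs with minimum $d$-degree at least $(\delta+\eps)\binom{s-d}{k-d}$ admit a Hamilton framework.

\begin{definition}[Robustness]\label{def:robust}
The \emph{property graph} of an $n$-vertex $t$-graph $K$ is the $s$-graph $Q$ on $V(K)$ whose edges are the sets $S$ with $K[S]\in\sP$. We say that $K$ \emph{robustly satisfies} $\sP$ if $\delta_1(Q)\ge(1-1/s^2)\binom{n-1}{s-1}$.
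\end{definition}

Property graphs go back to Lang~\cite{Lan23}. In~\cite{LS24} the same relative bound is imposed on the minimum $2t$-degree of $Q$. By averaging, that condition implies ours.

\subsection{Guests}
For positive integers $D$ and $\Delta$, a $k$-graph is \emph{$(D,\Delta)$-sparse} if its shadow graph has maximum degree at most $\Delta$ and is $D$-degenerate. The latter means that in some ordering every vertex has at most $D$ earlier neighbours.

\begin{definition}[Narrow]\label{def:narrow}
A $k$-graph $H$ is \emph{$(t,b)$-narrow} if one of the following holds:
\begin{enumerate}[(a)]
\item $H$ is a spanning subgraph of a blow-up of some $C_L^{k,t}$ with clusters of size at most $b$;
\item $H$ is $t$-partite, and one can delete at most $b$ vertices from its shadow graph so that all remaining components have order at most $b$.
\end{enumerate}
\end{definition}

A $t$-partite $n$-vertex $k$-graph whose shadow graph has bandwidth $b\ge1$ in the usual sense is $(t,\lceil\sqrt{bn}\,\rceil)$-narrow. So the classical formulation is covered too.

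\subsection{Sufficient conditions}
Our main result strengthens \cite[Theorem~3.5]{LS24} as follows.

\begin{theorem}[General Bandwidth Theorem]\label{thm:main}
For all $2\le k\le t$ and $s\ge2t$, there are $C$ and $n_0$ such that the following holds for all $n\ge n_0$ and all $D,\Delta\ge1$. Let $\sP$ be a family of $s$-vertex $t$-graphs that admits a Hamilton framework, and let $G$ be an $n$-vertex $k$-graph such that $K_t(G)$ robustly satisfies $\sP$. Then $G$ contains every $(D,\Delta)$-sparse $(t,b)$-narrow $k$-graph on $n$ vertices, where
\[
b=\Delta^{-C}\exp(-CD^{k-1})\,n .
\]
\end{theorem}

\subsection{Methodology}
The double logarithm in~\cite{LS24} arises because the host is first covered with blow-ups, which are then joined by smaller blow-ups found inside their clusters. We do not embed into blow-ups at all. They serve only as guides: each guest vertex is assigned a cluster of size $O(D)$, and may be mapped to any host vertex that can stand in for this cluster. As guides are never used up, a single blown-up closed walk, the \emph{hub}, can serve the entire guest. The key step is to find a hub from which a blown-up walk leads to \emph{every} reasonable target, with no loss in the cluster size. We map a separator of the guest to the hub and send each remaining component along such a walk to a place where there is room. In the same way we steer individual vertices to prescribed images.

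Several ingredients have a history. The hub is found by a variant of Mubayi's link-copying argument~\cite{Mub26}. Our version starts from an exponentially sparse family and acts on selected coordinates only, so that it can be applied twice in succession. Embedding along guides is a form of dependent random choice, and we use the greedy scheme of Fox and Sudakov~\cite{FS09}. Lee~\cite{Lee15} applied dependent random choice to guests of small bandwidth, and a passage from many cliques to sparse guests appears in work of Draganić and Sudakov~\cite{DS26}. The last vertices are placed by Montgomery's distributive absorption~\cite{Mon19}. The proof of Theorem~\ref{thm:main} uses the definitions of~\cite{LS24}, but none of its embedding results.

\subsection{Notation}
Logarithms are natural. A statement made under a hierarchy $x\gg y\gg z$ holds whenever each constant is small enough in terms of those to its left. The \emph{density} of a subset of a finite set is its relative size. A \emph{transversal} of a sequence of tuples selects one entry from each tuple. Transversals are counted with multiplicity.

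A \emph{fractional cover} of a hypergraph is a map $c$ from the vertices to $[0,1]$ with $c(e)\ge1$ for all edges $e$, where $c(X)=\sum_{v\in X}c(v)$. By linear programming duality, the least total weight of a fractional cover equals the largest size of a fractional matching.

By \emph{concentration} we mean the following standard form of Azuma's inequality (see \cite[Appendix~A]{LS24}). Suppose that a function $\psi$ on the $m$-subsets of a finite set changes by at most $\kappa$ when one element is exchanged. Then a uniformly random $m$-subset satisfies $\Pr(|\psi-\mathbb E\psi|\ge x)\le2\exp(-x^2/(2m\kappa^2))$.

\section{Proofs of the applications}\label{sec:applications}

\subsection{Degree conditions}
Let $\eps,1/t\gg1/s\gg1/n$, and let $G$ satisfy~\eqref{eq:degree}. By the Inheritance Lemma \cite[Lemma~4.3]{LS24}, all but an $e^{-\sqrt s}$ fraction of the $s$-sets through any given vertex induce a $k$-graph with minimum $d$-degree at least $(\delta_d^{\hf}(k,t)+\eps/2)\binom{s-d}{k-d}$. The clique graphs of such $k$-graphs admit a Hamilton framework by definition. Hence Theorem~\ref{thm:main} applies to $G$.

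\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
The guest is $(D,D)$-sparse, and $D^{-C}\ge\exp(-CD^{k-1})$. So it suffices to double the constant of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Every vertex of the guest has at most $D=\lfloor2tc(\log n)^{1/(k-1)}\rfloor$ neighbours. If $c$ is small, then $\exp(-CD^{k-1})\,n\ge\sqrt n$, and Theorem~\ref{thm:tradeoff} applies.
\end{proof}

These two deductions work for every host of Theorem~\ref{thm:main}, which gives the conjecture in its general form.

\begin{proof}[Proof of Corollary~\ref{cor:treewidth}]
An $n$-vertex graph of treewidth $w$ is $w$-degenerate. Moreover, it can be split into components of order at most $n^{2/3}$ by deleting at most $(w+1)n^{1/3}$ vertices. (Repeatedly delete a lowest bag whose subtree carries more than $n^{2/3}$ vertices, and discard that subtree.) So the guest is $(t,n^{2/3})$-narrow. For $c\le1/(6C)$, Theorem~\ref{thm:main} applies with $b\ge n^{1-2Cc}\ge n^{2/3}$.
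\end{proof}

\subsection{Lower bounds}
The second construction below follows an idea of Graham, Rödl and Ruciński~\cite{GRR00}.

\begin{proof}[Proof of Proposition~\ref{pro:sharp}]
Let $N$ be large and suppose that $\log N\le\eps m^{k-1}/(8k)$. In the random $k$-graph on $N$ vertices with edge probability $1-\eps/4$, the expected number of blow-ups of an edge with clusters of size $m$ is at most $N^{km}e^{-\eps m^k/4}\le N^{-km}$. By Chernoff's bound, there is thus a $k$-graph $G_0$ on $N$ vertices with no such blow-up and with $\delta_{k-1}(G_0)\ge(1-\eps/3)N$. Taking $N=n$ gives~(i).

For~(ii), put $h=12k$, $m=\lfloor D/(2k^2h)\rfloor$, $a=km$ and $N=\lfloor\exp(\eps m^{k-1}/(8k))\rfloor\le\sqrt n$. Let $G$ be an $n$-vertex blow-up of $G_0$ with clusters as equal as possible, together with all $k$-sets that meet some cluster twice. Then $\delta_{k-1}(G)\ge(1-\eps)n$. By the choice of $G_0$, every complete $k$-partite subgraph of $G$ has a part that meets fewer than $a$ clusters.

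Let $b$ be a multiple of $2a$ between $n/\sqrt N$ and $2n/\sqrt N$, and take disjoint $b$-sets $X_1,\dots,X_k$. Order each $X_i$ at random, cut it into \emph{cells} of $2a$ consecutive vertices and, for every $j$, place a complete $k$-partite $k$-graph on the $j$th cells of $X_1,\dots,X_k$. Let $H$ be the union of $h$ independent such $k$-graphs. Every vertex has at most $2akh\le D$ neighbours, and $b\le\exp(-cD^{k-1})\,n$ for small $c$.

Each $X_i$ has $J=hb/(2a)$ cells in total. If $H\subset G$, then there are an index $i$ and a map $\psi\colon X_i\to V(G_0)$, with fibres of size at most $2n/N\le2b/\sqrt N$, that takes fewer than $a$ values on each of at least $J/k$ cells. Fix $i$ and $\psi$. Replace the $h$ orderings of $X_i$ by sequences of independent uniform vertices. This decreases the probability of any event by a factor of at most $(b^b/b!)^h\le e^{hb}$. Now the cells are independent. A cell with fewer than $a$ values has at least $a$ entries that repeat an earlier value, which has probability at most $2^{2a}(4a/\sqrt N)^a\le N^{-a/3}$. Hence
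\[
\Pr(H\subset G)\le kN^b\cdot e^{hb}\cdot2^JN^{-aJ/(3k)}\le k\big((2e)^h/N\big)^b<1 .\qedhere
\]
\end{proof}

\section{Main steps of the proof}\label{sec:main}

For the rest of the paper, let $G$ and $\sP$ be as in Theorem~\ref{thm:main}. Put $V=V(G)$ and $K=K_t(G)$. Walks are taken in $K$ unless stated otherwise. We fix constants
\[
1/t,\,1/s\gg\alpha\gg1/N\gg1/\ell\gg\gamma\gg1/C_0\gg1/n .
\]

\subsection{Networks}
We first extract what we need from the framework. A \emph{port} is an element of $V^{t-1}$. Given a set $\cB$ of ports, let $\cE$ be the set of ordered edges $gv$ of $K$ with $g\in\cB$ and $v\in V$. Let $J\subset K$ be the $t$-graph obtained from $\cE$ by forgetting the order. A \emph{pin set} is a set $U\subset V$ with $1\le|U|\le100$ such that the ports $g$ with $gu\in\cE$ for all $u\in U$ have density at least $\gamma$. An $N$-set $W\subset V$ is \emph{spacious} if $J[W']$ has a perfect fractional matching for every $W'\subset W$ with $|W'|\ge(1-\alpha)N$.

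\begin{proposition}[Network]\label{pro:network}
There are sets $\cA$ and $\cB$ of ports with the following properties.
\begin{enumerate}[\upshape(N1)]
\item Every residue class modulo $t$ contains a positive $r\le\ell-3t$ such that, for all $a\in\cA$ and $g\in\cB$, the tuples $w\in V^r$ for which $awg$ is a walk have density at least $\gamma$.
\item Every residue class modulo $t$ contains an $r$ with $2t\le r\le\ell$ such that the closed walks starting with a port of $\cA$ have density at least $\gamma$ in $V^r$.
\item For every $v\in V$, the ports $g$ with $gv\in\cE$ have density at least $\alpha$.
\item At least $\alpha\binom nN$ of the $N$-sets are spacious.
\item Let $u,v\in V$ be distinct, and let $X\subset V$ have size at most $\gamma n$. Then the graph formed by the pin sets of size two has a $u$--$v$ path with at most $N$ inner vertices, none of which is in $X$.
\end{enumerate}
\end{proposition}

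We fix such $\cA$ and $\cB$. By (N3), every singleton is a pin set.

\subsection{Hubs}
Let $D\ge1$ be an integer, put $M=200D$, and let $0<\beta\le\exp(-C_0D^{k-1})$. These parameters may depend on $n$. A \emph{bundle} is an element of $V^M$. In unions and inclusions we identify a tuple with its set of entries. A sequence of bundles is a \emph{thick (closed) walk} if all of its transversals are (closed) walks.

For a bundle $Z$ and a set $T\subset V$, the \emph{closure} $\cl(Z,T)$ is the set of $v\in V$ with the following property: every $(k-1)$-subset of $T$ that forms an edge of $G$ with each entry of $Z$ also forms an edge with $v$. The closure contains $Z$, and it can only grow when $T$ shrinks.

\begin{definition}[Typical]
A bundle $Z$ is \emph{typical} for a pair $(A,T)$ of subsets of $V$ if the tuples $y\in V^{3D}$ with $|\cl(Z,T\cup y)\cap A|<\beta|A|$ have density at most $\beta^{M/4}$.
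\end{definition}

Typicality is preserved when $T$ shrinks. A \emph{box} is a tuple $(A_1,\dots,A_t)$ of non-empty subsets of $V$, not necessarily disjoint, such that $\cE$ has density at least $\gamma$ in $A_1\times\dots\times A_t$. A \emph{target} is a box or a pin set. The next result is the heart of the proof.

\begin{proposition}[Hub]\label{pro:hub}
Let $r$ be as in \textup{(N2)}. There is a thick closed walk $Z_1,\dots,Z_r$ with the following property. For every target and every residue class modulo $t$, there is a thick walk $Y_1,\dots,Y_h$, with $h$ in that class and $3t\le h\le\ell$, such that
\begin{enumerate}[\upshape(H1)]
\item $Y_i=Z_i$ for $i\le t$, and if the target is a pin set, then it is the set of entries of $Y_h$;
\item each $Z_i$ is typical for $\big(V,\ \bigcup_{j\ne i}Z_j\cup Y_{t+1}\cup\dots\cup Y_{2t-1}\big)$;
\item each $Y_i$ with $i>t$ is typical for $\big(B_i,\ \bigcup_{j\ne i}Y_j\big)$, except possibly $Y_h$ when the target is a pin set.
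\end{enumerate}
Here $(B_{h-t+1},\dots,B_h)$ is the target if this is a box, and $B_i=V$ in all other cases.
\end{proposition}

We call $Z_1,\dots,Z_r$ the \emph{hub}, and $Y_1,\dots,Y_h$ a \emph{branch} of order $h$ to the target.

\subsection{Packing and absorption}
A branch lets us embed a small piece of the guest into a box, but gives no control over which vertices of the box are used. We therefore phrase the packing problem as a game.

\begin{proposition}[Packing]\label{pro:packing}
Let $V'\subset V$ with $|V'|\ge(1-\gamma)n$, and let $p\ge\sqrt n$ be an integer. Consider a finite sequence of sets, each of size at most $\gamma p$ and coloured with $\mathbb Z_t$, whose sizes sum to $|V'|-p$. One round is played for each set. We name a shift $\sigma\in\mathbb Z_t$ and a box $(A_1,\dots,A_t)$ whose parts each consist of at least $\gamma p$ unused vertices of $V'$. An adversary then maps the set injectively so that each colour $c$ goes into $A_{c+\sigma}$, and the images become used. In this game we have a strategy for completing all rounds.
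\end{proposition}

\begin{proposition}[Absorber]\label{pro:absorber}
Let $m$ and $q$ be integers with $\sqrt n\le m\le\gamma^2n$ and $0\le q\le m$, and let $R\subset V$ have size $m+q$. Then there are a set $X\supseteq R$ of at most $400Nm$ vertices and a list of $|X|-q$ pin sets such that, for every $q$-set $R_0\subset R$, the list has a system of distinct representatives that consists of the vertices of $X\sm R_0$.
\end{proposition}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $C=25C_0$ and $\beta=\Delta^{-C_0}\exp(-C_0D^{k-1})$, so that $b=\beta^{25}n$. Let $H$ be a $(D,\Delta)$-sparse $(t,b)$-narrow $k$-graph on $n$ vertices. Its existence implies $b\ge1$. Hence
\begin{equation}\label{eq:beta}
\beta^{12}n\ge\sqrt n,\qquad D\le\log n\qquad\text{and}\qquad\beta(\Delta+1)^{3\ell}\le\gamma^2 .
\end{equation}
Distances and components in $H$ always refer to its shadow graph.

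\medskip\noindent\emph{Step 1: Cutting the guest.}
We first find an $r$ as in (N2), a map $\chi\colon V(H)\to[r]$ and a set $S_0$ of at most $\beta^{14}n$ vertices such that
\begin{itemize}
\item $\chi$ maps every edge injectively into $t$ cyclically consecutive elements of $[r]$,
\item $\chi(x)\in[t]$ for all $x\notin S_0$, and
\item deleting $S_0$ leaves components of order at most $2\beta^{10}n$.
\end{itemize}
In case (b) of Definition~\ref{def:narrow} this is immediate. In case (a) we have $L\ge n/b>\ell$. Choose $r\equiv L\pmod t$. Let $\chi$ take the values $1,\dots,r$ on the first $r$ clusters, and the values $1,\dots,t,1,\dots,t,\dots$ on the following ones. Put the first $r$ clusters into $S_0$. Then go around the cycle, and add the next $t$ clusters to $S_0$ whenever at least $\beta^{10}n$ vertices have been passed since the last addition. This gives $|S_0|\le(\ell+t\beta^{-10})b\le\beta^{14}n$.

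Starting from $S=S_0$, add vertices with more than $2D$ neighbours in $S$, one at a time, for as long as possible. The final set spans at least $2D|S\sm S_0|$ and at most $D|S|$ edges of the shadow graph. So $|S|\le2|S_0|$. Let $S^+$ be the set of vertices within distance $3\ell$ of $S$. By~\eqref{eq:beta}, we have $|S^+|\le\beta^{12}n$.

Consider the components left after deleting $S$. Let $H_1$ and $H_2$ be disjoint unions of components with
\[
\beta^2n\le|H_1|\le2\beta^2n\qquad\text{and}\qquad\beta^5n\le|H_2|\le2\beta^5n .
\]
The other components are called \emph{blocks}. The part of a block inside $S^+$ is its \emph{collar}, and the rest is its \emph{core}.

\medskip\noindent\emph{Step 2: Reserving vertices.}
Put $m=\lceil\beta^3n\rceil$ and $p=\lceil\beta^6n\rceil$. Let $q$ be $|H_2|-p$ plus the total size of the collars. Then $0\le q\le3\beta^5n\le m$. We choose a set $R\subset V$ of size $m+q$ such that
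\begin{equation}\label{eq:reservoir}
|\cl(Z,T)\cap R|\ge\tfrac12\beta^3|\cl(Z,T)|\qquad\text{whenever $|T|\le3\ell M$ and $|\cl(Z,T)|\ge\beta^8n$.}
\end{equation}
A random set has this property. Indeed, by~\eqref{eq:beta} there are at most $\exp((\log n)^3)$ pairs $(Z,T)$, and by Chernoff's bound for the hypergeometric distribution each fails with probability at most $\exp(-\sqrt n/8)$. Apply Proposition~\ref{pro:absorber} to obtain $X\supseteq R$ and a list of pin sets. Note that $|X|\le400Nm\le\beta^2n$.

By~\eqref{eq:beta}, we can greedily select $|X|-q$ vertices of $H_1\sm S^+$ and $p$ vertices of $H_2\sm S^+$ whose pairwise distances exceed $3\ell$. We call them \emph{pins}.

\medskip\noindent\emph{Step 3: Assigning bundles.}
Fix a hub $Z_1,\dots,Z_r$. In Step~5, every block will receive a branch to a box, and every pin $x^*$ will receive a branch to a pin set, of order congruent to $\chi(x^*)$ modulo $t$. We now describe how any such choice assigns a bundle $Z_x$ and a set $A_x\subset V$ to each $x\in V(H)$.

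First we define \emph{heights}. If $x$ lies in a block whose branch has order $h$, then
\[
\rho(x)=\min\big\{h-t,\ \max\{0,\dist(x,S)-2\}\big\}.
\]
If a pin $x^*$ has a branch of order $h$ and $\dist(x,x^*)<h-t$, then $\rho(x)=h-t-\dist(x,x^*)$. All other vertices have height zero. The heights of neighbours differ by at most one.

If $\rho(x)=0$, put $Z_x=Z_{\chi(x)}$ and $A_x=V$. Otherwise, let $i$ be the element of $\{\rho(x)+1,\dots,\rho(x)+t\}$ that is congruent to $\chi(x)$ modulo $t$. Put $Z_x=Y_i$ and $A_x=B_i$, using the branch that defines $\rho(x)$. Let $T_x$ be the union of the bundles of the neighbours of $x$. We claim the following.
\begin{enumerate}[(G1)]
\item For every edge $e$ of $H$, all transversals of $(Z_x)_{x\in e}$ are edges of $G$.
\item If $x$ is not a pin, then $Z_x$ is typical for $(A_x,T_x)$, and $|T_x|\le2\ell M$.
\item The entries of the bundle of a pin form its pin set. If $x$ is in the core of a block whose branch has order $h$ and leads to $(A_1,\dots,A_t)$, then $A_x=A_{\chi(x)-h}$, with the index taken modulo $t$.
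\end{enumerate}
If all vertices of $e$ have height zero, then (G1) holds because the hub is a thick closed walk. Otherwise $e$ avoids $S$, and only one branch is involved. By (H1), the rule $Z_x=Y_i$ is then also valid for the vertices of $e$ of height zero. The indices $i$ of the vertices of $e$ are distinct modulo $t$ and lie among $t+1$ consecutive integers. So they lie among $t$ consecutive integers, and (G1) follows.

In particular, neighbours have different indices, and a vertex with a hub bundle sees no branch bundle beyond $Y_{2t-1}$. Moreover, each closed neighbourhood involves at most one branch, and only the pin itself receives the last bundle of a branch to a pin set. So (G2) follows from (H2) and (H3). Finally, (G3) holds since pins and core vertices have height $h-t$.

\medskip\noindent\emph{Step 4: The embedding rule.}
We construct $\phi\colon V(H)\to V$ one vertex at a time. We treat $S$, then $H_1$, then the blocks one by one, and then $H_2$. Within each of these sets we follow a $D$-degenerate ordering, but we postpone all pins to the very end. By the choice of $S$, every vertex other than a pin has at most $3D$ earlier neighbours.

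Each pin will be mapped to an entry of its bundle. Any other vertex $x$, whose earlier neighbours have images $y_1,\dots,y_j$, will be mapped into its \emph{candidate set} $\cl(Z_x,T_x\cup\{y_1,\dots,y_j\})$. This makes $\phi$ a homomorphism. To see this, represent each embedded vertex by its image and each other vertex by an arbitrary entry of its bundle. By (G1), all representations of an edge of $H$ are edges of $G$ at the start. By the definition of the closure, this remains true after each step.

To keep the candidate sets large, we maintain the following invariant for every unembedded vertex $x$ that is not a pin.
\begin{itemize}
\item[($*$)] If the embedded neighbours of $x$ have images $y_1,\dots,y_j$, then the tuples $(y_{j+1},\dots,y_{3D})$ with $|\cl(Z_x,T_x\cup\{y_1,\dots,y_{3D}\})\cap A_x|<\beta|A_x|$ have density at most $\beta^{12(3D+1-j)}$ in $V^{3D-j}$.
\end{itemize}
For $j=0$ this follows from (G2), as $M/4\ge12(3D+1)$. The bound in ($*$) is always less than $1$. So when the turn of $x$ comes, its candidate set has at least $\beta|A_x|$ vertices in $A_x$. Call an image for $x$ \emph{forbidden} if it would destroy ($*$) for some neighbour of $x$. By Markov's inequality and~\eqref{eq:beta}, at most $\Delta\beta^{12}n\le\beta^{11}n/4$ images are forbidden.

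To embed $x$ we only consult the bundles and sets assigned within distance two of $x$. Vertices within distance two of $S$ have height zero whichever branches are chosen. Hence the branches for a component need not be chosen until we start to embed it.

\medskip\noindent\emph{Step 5: Carrying out the embedding.}
Give the pins of $H_1$ branches to the pin sets in the list from Step~2, one for each. Embed $S$ and $H_1$, apart from the pins, injectively into $V\sm X$. This is possible since the candidate sets have size at least $\beta n$, while at most $5\beta^2n$ vertices are used, forbidden or in $X$.

Let $V'$ be the set of unused vertices outside $X$. Then $|V'|\ge(1-\gamma)n$, and
\[
|V'|=n-|X|-|S|-\big(|H_1|-|X|+q\big)=n-|S|-|H_1|-q .
\]
By the definition of $q$, this exceeds the total size of the cores by exactly $p$. Each core has size at most $2\beta^{10}n\le\gamma p$. We may thus follow the strategy of Proposition~\ref{pro:packing} for the cores, coloured by $\chi$.

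When the strategy names a box and a shift $\sigma$, we give the current block a branch to this box of order $h\equiv-\sigma\pmod t$. Every vertex $x$ of the block then has at least $\beta\gamma p\ge\beta^8n$ candidates in $A_x$. We map each core vertex $x$ into $A_x$, where at most $2\beta^{10}n$ vertices get used during the round. By (G3), this is a legal move of the adversary. We map each collar vertex into $R$. By~\eqref{eq:reservoir} it has at least $\beta^{11}n/2$ candidates there, of which at most $\beta^{12}n$ are used. In both cases some candidate is neither used nor forbidden.

After the last block, exactly $p$ vertices of $V'$ are unused. Give the $p$ pins of $H_2$ branches to these $p$ singletons. Embed the other vertices of $H_2$ injectively into $R$. By~\eqref{eq:reservoir}, each has at least $\beta^4n/2>q+\beta^{11}n$ candidates there, so this is possible.

Now exactly $q$ vertices of $R$ are used. By Proposition~\ref{pro:absorber}, we can map the pins of $H_1$ bijectively onto the rest of $X$, each into its own pin set. The pins of $H_2$ cover the rest of $V'$. So $\phi$ is a bijective homomorphism, and $H\subset G$.
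\end{proof}

\section{Hubs}\label{sec:hubs}

\subsection{Symmetrisation}
Let $\cW\subset V^r$, and let $\mathbf X=(X_1,\dots,X_r)$ be a sequence of bundles. The \emph{pattern} of $\mathbf X$ is the function $[M]^r\to\{0,1\}$ that records which transversals lie in $\cW$. Its mean is the \emph{weight} of $\mathbf X$.

Given $O\subset V$, we call $\cW$ \emph{local at $i$ over $O$} if membership of $(x_1,\dots,x_r)$ in $\cW$ is unaffected when $x_i$ is replaced by a vertex that forms edges of $G$ with exactly the same $(k-1)$-subsets of $O\cup\{x_j\colon j\ne i\}$. A sequence is a walk if and only if the entries at any $k$ out of $t$ consecutive positions form an edge of $G$. So being a walk is a local condition.

As in Mubayi's argument~\cite{Mub26}, the next lemma rests on two facts: links can be copied, and a vertex has only $\exp(O(M^{k-1}))$ possible links on $O(M)$ vertices.

\begin{lemma}[Symmetrisation]\label{lem:symmetrisation}
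For all $k$, $r$, $C_1$ and $\delta>0$, there is $C_2$ such that the following holds for every $M$. Let $B_1,\dots,B_r\subset V$ be non-empty, and put $\Omega=B_1^M\times\dots\times B_r^M$. Let $|O|\le C_1M$, and let $\cW\subset V^r$ be local over $O$ at every $i\in I\subset[r]$. Suppose that the sequences of weight at least $\delta$ have density at least $\exp(-C_1M^k)$ in $\Omega$. Then the sequences of weight at least $2^{-r}\delta$ whose pattern does not depend on the coordinates in $I$ have density at least $\exp(-C_2M^k)$ in $\Omega$.
\end{lemma}

\begin{proof}
We treat the elements of $I$ one at a time, adjusting $\delta$ and $C_1$ after each step. Let $\cF\subset\Omega$ have density at least $\exp(-C_1M^k)$, and suppose that its members have weight at least $\delta$ and patterns independent of the coordinates treated so far. Let $i$ be the next coordinate. Put $\tau=\exp(-C'M^{k-1})$, where $C'$ is large in terms of $k$, $r$, $C_1$ and $\delta$.

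Fix the bundles $X_j$ with $j\ne i$. Classify the vertices of $B_i$ by the $(k-1)$-subsets of $O\cup\bigcup_{j\ne i}X_j$ with which they form an edge. There are at most $2^{((r+C_1)M)^{k-1}}\le\tau^{-1/2}$ classes. Call a vertex \emph{rare} if its class has density less than $\tau$ in $B_i$. The rare vertices have density at most $\tau^{1/2}$. So the bundles $X_i$ with at least $\delta M/2$ rare entries have density at most
\[
2^M\tau^{\delta M/4}\le\tfrac12\exp(-C_1M^k).
\]
Remove all sequences with such an $X_i$ from $\cF$. What remains has density at least $\frac12\exp(-C_1M^k)$, and hence so does its projection to the coordinates other than $i$.

Consider a remaining $\mathbf X$. At least $\delta M/2$ values of the $i$th index give a slice of the pattern with mean at least $\delta/2$. For one of these values, the entry $v$ of $X_i$ is not rare. Replace $X_i$ by any bundle whose entries all lie in the class of $v$. By locality, every slice of the new pattern equals the chosen slice. So the new sequence has weight at least $\delta/2$, and its pattern depends neither on $i$ nor on the coordinates treated earlier. The replacements have density at least $\tau^M$ in $B_i^M$. Hence the new sequences have density at least $\frac12\exp(-(C_1+C')M^k)$ in $\Omega$.
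\end{proof}

\subsection{Typical bundles}

\begin{lemma}\label{lem:typical}
Let $A\subset V$ be non-empty and $|T|\le2\ell M$. Then the bundles that are not typical for $(A,T)$ have density at most $\beta^{M/2}$ in $A^M$.
\end{lemma}

\begin{proof}
Fix $y\in V^{3D}$. The set $\cl(Z,T\cup y)$ is determined by a family of $(k-1)$-subsets of $T\cup y$. So it takes at most $2^{(3\ell M)^{k-1}}\le\beta^{-M/4}$ values as $Z$ varies, and it always contains $Z$. A random $Z\in A^M$ lies in a given set with fewer than $\beta|A|$ vertices in $A$ with probability at most $\beta^M$. Hence $|\cl(Z,T\cup y)\cap A|<\beta|A|$ holds with probability at most $\beta^{3M/4}$. Now average over $y$ and apply Markov's inequality.
\end{proof}

\subsection{Finding the hub}

\begin{proof}[Proof of Proposition~\ref{pro:hub}]
The constants $\delta$, $C_1$ and $C_2$ below depend only on $k$, $t$, $\ell$ and $\gamma$. In particular, they do not depend on the target, and $C_0$ is large in terms of them.

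\medskip\noindent\emph{Step 1: The hub.}
Let $\cW$ consist of the pairs $(z,y)\in V^r\times V^{t-1}$ such that $z$ is a closed walk, $y\in\cA$ and $z_1\dots z_ty$ is a walk. By (N2) and a rotation, the closed walks with $z_{t+1}\dots z_{2t-1}\in\cA$ have density at least $\gamma$. Conditioning on $z_1,\dots,z_t$ and using the Cauchy--Schwarz inequality, we see that $\cW$ has density at least $\gamma^2$. So a random sequence of $r+t-1$ bundles has weight at least $\gamma^2/2$ with probability at least $\gamma^2/2$.

The set $\cW$ is local at the first $r$ coordinates over the empty set. Lemma~\ref{lem:symmetrisation} therefore gives a family $\cF$ of sequences $(\mathbf Z,\mathbf Y)=(Z_1,\dots,Z_r,Y_{t+1},\dots,Y_{2t-1})$, of density at least $2\exp(-C_1M^k)$, with the following two properties. The sequence $\mathbf Z$ is a thick closed walk. At least a $\delta$ fraction of the transversals $y$ of $\mathbf Y$ are \emph{exits}, meaning that $y\in\cA$ and $zy$ is a walk for every transversal $z$ of $Z_1,\dots,Z_t$.

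By Lemma~\ref{lem:typical}, the sequences $(\mathbf Z,\mathbf Y)$ that violate (H2) have density at most $\ell\beta^{M/2}$. Since $\ell\beta^{M/4}<\exp(-C_1M^k)$, averaging gives a sequence $\mathbf Z$ such that
\begin{enumerate}[(i)]
\item the $\mathbf Y$ with $(\mathbf Z,\mathbf Y)\in\cF$ have density at least $\exp(-C_1M^k)$, and
\item the $\mathbf Y$ for which (H2) fails have density at most $\beta^{M/4}$.
\end{enumerate}
This is our hub. Put $Y_i=Z_i$ for $i\le t$.

\medskip\noindent\emph{Step 2: The branches.}
Choose $r'$ as in (N1) so that $h=r'+3t-1$ lies in the required residue class. Suppose first that the target is a box. Let $\cW'$ consist of the tuples $(x_{t+1},\dots,x_h)$ such that $zx_{t+1}\dots x_h$ is a walk for every transversal $z$ of $Z_1,\dots,Z_t$. This set is local at every coordinate over $O=Z_1\cup\dots\cup Z_t$.

By the definition of a box and (N1), every exit is extended to a member of $\cW'$ by at least a $\gamma^2$ fraction of $B_{2t}\times\dots\times B_h$. Take any $\mathbf Y$ as in~(i), and add independent random bundles $Y_i\in B_i^M$ for $2t\le i\le h$. The expected weight is at least $\delta\gamma^2$. So the weight is at least $\delta\gamma^2/2$ with probability at least $\delta\gamma^2/2$.

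We can thus apply Lemma~\ref{lem:symmetrisation} again, now to all coordinates. A constant pattern of positive weight is identically $1$. Hence the sequences $(Y_{t+1},\dots,Y_h)$ that make $Y_1,\dots,Y_h$ a thick walk have density at least $\exp(-C_2M^k)$ in $B_{t+1}^M\times\dots\times B_h^M$. By~(ii) and Lemma~\ref{lem:typical}, those that violate (H2) or (H3) have density at most
\[
\beta^{M/4}+\ell\beta^{M/2}<\exp(-C_2M^k).
\]
So the required branch exists.

If the target is a pin set $U$, we fix a bundle $Y_h$ whose set of entries is $U$, and drop the last coordinate. We let $\cW'$ consist of the tuples for which $zx_{t+1}\dots x_{h-1}u$ is a walk for all $z$ as above and all $u\in U$, and we add $U$ to $O$. By the definition of a pin set and (N1), every exit again extends with density at least $\gamma^2$. The rest of the argument is unchanged.
\end{proof}

\section{Networks}\label{sec:networks}

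In this section we prove Proposition~\ref{pro:network}. We first find the required structure in samples of constant size, and then transfer it to $K$. Let $Q$ be the property graph, and write $F(S)=F(K[S])$ for $S\in Q$. Put $\alpha_1=s^{-t}$. Let $\ell_0$ be large in terms of $N$, and let $\xi$ be small in terms of $\ell_0$. As both are functions of the earlier constants, we may assume that $\xi\gg1/\ell$.

\subsection{Samples}
We say that $v\in V$ \emph{likes} an $N$-set $W$ if $\{v,x_2,\dots,x_s\}\in Q$ holds with probability at least $1-1.1/s^2$ for independent uniform $x_2,\dots,x_s\in W$. By Definition~\ref{def:robust} and concentration, a given vertex $v$ likes a random $N$-set $W$ with probability $1-e^{-\Omega(N)}$. The same holds conditionally on $v\in W$. So with probability $1-Ne^{-\Omega(N)}$, the set $W$ is liked by all of its vertices.

\begin{lemma}\label{lem:sample}
If an $N$-set $W$ is liked by all of its vertices, then there is a set of ports $\cT_W\subset W^{t-1}$, each with distinct entries, such that the following holds.
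\begin{enumerate}[\upshape(S1)]
\item For all $g,g'\in\cT_W$ and $r\ge\ell_0$, there is a walk $gwg'$ with $w\in W^r$ in which any $t-1$ consecutive entries form a port of $\cT_W$.
\item For every $W'\subset W$ with $|W'|\ge(1-\alpha)N$, there is a perfect fractional matching of $K[W']$ supported on edges that contain a port of $\cT_W$.
\item If $v\in V$ likes $W$, then $v$ forms an edge of $K$ with at least $\alpha_1N^{t-1}$ ports of $\cT_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first find a dominant tight component of $Q[W]$. Fix $v\in W$. Let $p_1\ge p_2\ge\dots$ be the probabilities that $\{v,x_2,\dots,x_s\}$ lies in the various tight components. Resample $x_2,\dots,x_s$ one at a time. With probability at least $1-1.1/s$, all $s$ sets that we see are edges of $Q$. In that case the first and the last, which are independent, lie in the same tight component. Hence $\sum_ip_i^2\ge1-1.1/s$. As $s\ge4$, this gives $p_1\ge0.725$. Since also $\sum_ip_i^2\le1-2p_1(1-p_1)$, we obtain $p_1\ge1-0.8/s$.

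For any two vertices of $W$, some choice of $x_2,\dots,x_s$ leads to the most likely component for both. So these components coincide. We have thus found a tight component $Q_W$ of $Q[W]$ with
\begin{equation}\label{eq:giant}
\Pr\big(\{v,x_2,\dots,x_s\}\notin Q_W\big)\le0.8/s\qquad\text{for all $v\in W$.}
\end{equation}
By (F1) and (F4), all $F(S)$ with $S\in Q_W$ lie in one tight component $K_W$ of $K[W]$.

Consider the digraph on the ordered edges of $K_W$ with arcs $x_1\dots x_t\to x_2\dots x_{t+1}$. Along arcs we can rotate an ordered edge. By rotating, taking one step and rotating again, we can replace any one entry in its position, provided that the result is an edge. It follows that every arc can be undone, so each weak component of the digraph is strongly connected. It also follows that each component contains an ordering of every edge of $K_W$.

By (F3), some component $\Gamma$ has a closed directed walk of length $1\bmod t$. Rotation gives one of length $t$. So any two elements of $\Gamma$ are joined by directed walks of all sufficiently large lengths, where the bound depends only on $N$ and $t$. Let $\cT_W$ be the set of initial ports of the elements of $\Gamma$. By rotation, this is also the set of their final ports, and (S1) follows. Moreover, for each $e\in K_W$ and $u\in e$, some ordering of $e\sm\{u\}$ lies in $\cT_W$.

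For (S2) we use the fractional form of an argument of Daykin and Häggkvist~\cite{DH81}. Suppose that $K_W[W']$ has a fractional cover $c$ with mean $\bar c<1/t$. Let $v\in W'$ minimise $c$, and take $x_2,\dots,x_s$ independent and uniform in $W'$. By~\eqref{eq:giant}, the set $S=\{v,x_2,\dots,x_s\}$ lies in $Q_W$ with probability at least $1-0.8(1-\alpha)^{1-s}/s>1-1/s$. In this event (F2) gives $c(S)\ge s/t$, that is,
\[
\sum_{i=2}^s\big(c(x_i)-c(v)\big)\ge s\big(1/t-c(v)\big).
\]
The left side is non-negative and has mean $(s-1)(\bar c-c(v))$. This contradicts Markov's inequality.

For (S3), take $x_1,\dots,x_s$ independent and uniform in $W$. With probability at least $1/2$, we have $S=\{x_1,\dots,x_s\}\in Q_W$ and $S'=\{v,x_2,\dots,x_s\}\in Q$. We claim that $S$ then contains a port of $\cT_W$ that forms an edge with $v$. If $v\in W$, then $S'\in Q_W$, and any edge of $F(S')$ through $v$ provides one. If $v\notin W$, then $F(S)\cup F(S')$ is connected by (F4). Follow a connecting sequence of edges from $F(S)$ until it first meets $v$. The edge before that lies in $K_W[S]$, and its intersection with the next edge provides the port. A union bound over the at most $s^{t-1}$ positions of the port shows that such ports have density at least $s^{1-t}/2\ge\alpha_1$.
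\end{proof}

\subsection{Transferring walks}
Let $I=\{\ell_0,\dots,\ell_0+t-1\}$. For ports $g$ and $g'$, we write $g\to g'$ if, for every $r\in I$, the tuples $w\in V^r$ for which $gwg'$ is a walk have density at least $\xi$. An $N$-set $W$ is \emph{good} if it is liked by all of its vertices and $g\to g'$ holds for all disjoint $g,g'\in\cT_W$.

\begin{lemma}\label{lem:good}
A random $N$-set is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
Fix $r\in I$ and put $h=r+2t-2$. Call a walk of order $h$ \emph{poor} if fewer than $\xi n^r$ walks of order $h$ have the same initial and final ports. The poor walks have density less than $\xi$ in $V^h$. By (S1), it suffices to show that a random $N$-set contains a poor walk with disjoint end ports with probability at most $1/(4t)$.

Suppose otherwise. Then there is $(i_1,\dots,i_h)\in[N]^h$ such that the set $\cW$ of all $x\in V^N$ for which $x_{i_1}\dots x_{i_h}$ is such a walk has density at least $\delta=N^{-h}/(8t)$. Any $t$ consecutive indices $i_j$ are distinct, and so are the $2t-2$ indices of the end ports.

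Choose $X_1,\dots,X_N\in V^h$ independently at random. Applying Jensen's inequality once for each coordinate, as in~\cite{Erd64}, we find that all transversals lie in $\cW$ with probability at least $\delta^{h^N}$. Let $y_j$ be the $j$th entry of $X_{i_j}$. Any $t$ consecutive entries of $y=y_1\dots y_h$ extend to a transversal, and so do its two end ports together. Hence $y$ is a poor walk whenever all transversals lie in $\cW$. But $y$ is uniform in $V^h$, and $\delta^{h^N}>\xi$. This is a contradiction.
\end{proof}

\subsection{Choosing the ports}
The sets $\cT_W$ of different samples need not agree. As in \cite[\S11]{LS24}, we resolve this with a well-connected subgraph of an auxiliary graph on the ports. We use the following lemma of Sudakov, Szemerédi and Vu~\cite{SSV05}; see also \cite[\S5]{FS11}.

\begin{lemma}\label{lem:BSG}
For every $\delta>0$ there is $\delta'>0$ such that the following holds for large $m$. Every bipartite graph with parts of size $m$ and at least $\delta m^2$ edges has subsets $A$ and $B$ of the two parts, each of size at least $\delta'm$, such that any $a\in A$ and $b\in B$ are joined by at least $\delta'm^2$ paths of length three.
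\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:network}]
Let $W$ be a random $N$-set, and reset $\cT_W=\emptyset$ if $W$ is not good. We repeatedly use that $j$ given vertices lie in $W$ with probability at most $(N/n)^j$. Call a port $f$ with distinct entries \emph{central} if $\Pr(f\in\cT_W\mid f\subset W)\ge\alpha_1^2/6$.

Choose a random pair $(a,f)$ of ports in $W$ with $2t-2$ distinct entries. By Lemma~\ref{lem:good} and (S3), both lie in $\cT_W$ with probability at least $\alpha_1^2/3$. The probability that $f$ lies in $\cT_W$ without being central is at most $\alpha_1^2/6$. Hence the pairs $(a,f)$ with $a\to f\to a$ and $f$ central have density at least $\alpha_1^2/7$ in $V^{t-1}\times V^{t-1}$. Apply Lemma~\ref{lem:BSG} to this bipartite graph. We obtain a constant $\alpha_2=\delta'$, depending only on $s$ and $t$, and sets $\cA$ and $\cB_0$. All ports of $\cB_0$ are central. Define
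\[
\cB=\{g\in V^{t-1}\colon\text{$f\to g$ for at least $\xi n^{t-1}$ ports $f\in\cB_0$}\}.
\]

For $a\in\cA$ and $g\in\cB$, there are at least $\alpha_2\xi n^{3(t-1)}$ chains $a\to f'\to a'\to f\to g$. Concatenating walks gives (N1), with density $\alpha_2\xi^5$, for $r=3(t-1)+3\ell_0+r'$ and every $r'\in I$. Each $a\in\cA$ has at least $\alpha_2n^{t-1}$ ports $f$ with $a\to f\to a$. This gives (N2), with density $\alpha_2^2\xi^2$, for $r=2(t-1)+\ell_0+r'$ and every $r'\in I$.

Call $W$ \emph{excellent} if it is good and $\cT_W\subset\cB$. We claim that this has probability at least $\alpha_3=\alpha_1^2\alpha_2/20$. By centrality, $\mathbb E|\cT_W\cap\cB_0|\ge3\alpha_3N^{t-1}$. So $|\cT_W\cap\cB_0|\ge\alpha_3N^{t-1}$ with probability at least $2\alpha_3$. In this event, every $g\in\cT_W$ is disjoint from some $f\in\cT_W\cap\cB_0$, and then $f\to g$. On the other hand, there are at most $\xi n^{2t-2}$ pairs with $f\in\cB_0$, $g\notin\cB$ and $f\to g$. So $W$ contains such a pair with distinct entries with probability at most $\xi N^{2t-2}\le\alpha_3$. This proves the claim.

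Excellent sets are spacious by (S2), which gives (N4). Given $v\in V$, the set $W$ is excellent and liked by $v$ with probability at least $\alpha_3/2$. By (S3), the expected number of ports $g\subset W$ with $gv\in\cE$ is then at least $\alpha_1\alpha_3N^{t-1}/2$. This gives (N3).

For (N5), choose an excellent $W$ that is liked by $u$ and $v$, avoids $X\cup\{u,v\}$ and has the following property. Whenever $gx,gy\in\cE$ for some $g\in W^{t-1}$ and distinct $x,y\in W\cup\{u,v\}$, the pair $\{x,y\}$ is a pin set. Such a set exists, since the last two requirements fail with probability at most $2\gamma N$ and $\gamma(N+1)^{t+1}$, respectively. By (S3) and (S1), there is a walk $x_0x_1\dots x_{jt}$ from $x_0=u$ to $x_{jt}=v$ in which any $t-1$ consecutive inner entries form a port of $\cT_W\subset\cB$. The port between $x_{it}$ and $x_{(i+1)t}$ forms an edge with both of them. So these two vertices are equal or form a pin set. Hence $x_0,x_t,\dots,x_{jt}$ contains the required path.
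\end{proof}

\section{Packing and absorption}\label{sec:packing}

\subsection{Packing}
We use the Weak Hypergraph Regularity Lemma (see~\cite{KNRS10}). A $t$-set of disjoint vertex sets in a $t$-graph is \emph{$\eps$-regular} if the density of crossing edges changes by at most $\eps$ on passing to subsets of relative size at least $\eps$. The lemma states that for all $t$ and $\eps$ there is $j_0$ with the following property. In every large $t$-graph, all but an $\eps$ fraction of the vertices can be split into $j$ clusters of equal size, with $1/\eps\le j\le j_0$, so that all but $\eps j^t$ of the $t$-sets of clusters are $\eps$-regular.

Regularity alone would leave a constant fraction of the vertices uncovered, which is far more than $p$. We therefore apply it to parts of size about $p$, and pass the leftover of each part on to the next.

\begin{proof}[Proof of Proposition~\ref{pro:packing}]
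Introduce constants with $\alpha\gg\eta\gg1/N\gg\eps\gg1/j_0\gg\gamma$. Split $V'$ at random into parts of size between $p$ and $2p$. By (N3), (N4) and concentration, we may assume that every part $B$ has the following properties.
\begin{enumerate}[(i)]
\item For every $v\in V$, the ports $g$ with $gv\in\cE$ have density at least $\alpha/2$ in $B^{t-1}$.
\item At least an $\alpha/2$ fraction of the $N$-subsets of $B$ are spacious.
\end{enumerate}
We work through the parts in turn, and stop as soon as the game is over. We show that whenever a part has been completed, at most $7\eta p$ vertices of the completed parts are unused. Since at least $p$ vertices of $V'$ are always unused, the game must then end before the last part is completed.

Let $B$ be the current part. At any time, let $B'$ be its set of unused vertices, and let $U$ be the set of unused vertices in earlier parts. At the start, $|U|\le7\eta p$.

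\medskip\noindent\emph{Step 1: Covering the leftover.}
While $|U|\ge\eta p$, we name $(B',\dots,B',U)$ and a shift that sends a largest colour class to $U$. These rounds use at most $7t\eta p$ vertices of $B$ in total. So by~(i), the density of $\cE$ in the named tuple stays above $\alpha/2-7t^2\eta\ge\gamma$, and it is indeed a box. From now on, $B'$ denotes the set left at the end of this step.

\medskip\noindent\emph{Step 2: A fractional matching.}
Apply the regularity lemma to $J[B']$. Call a $t$-set of clusters \emph{useful} if it is $\eps$-regular with density at least $2\eps$. Let $J'$ consist of the crossing edges of the useful sets. Then $J'$ misses at most $5\eps|B|^t$ edges of $J[B']$.

We claim that $J'$ has a fractional matching of size at least $(|B'|-\eta|B|)/t$. Otherwise it has a fractional cover $c$ of smaller total weight. Extend $c$ to $B\sm B'$ by the value $1/t$, so that its mean on $B$ is less than $(1-\eta)/t$. By concentration and a union bound, with probability greater than $1-\alpha/2$ a random $N$-set $W\subset B$ satisfies $c(W)<N/t$ and $|W\sm B'|\le\alpha N$, and contains no edge of $J[B']\sm J'$. By~(ii), some such $W$ is spacious. Then $J'[W\cap B']$ has a perfect fractional matching, which forces $c(W)\ge N/t$. This contradiction proves the claim.

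For a useful set $E$, let $\omega(E)$ be the total weight of this fractional matching on the crossing edges of $E$.

\medskip\noindent\emph{Step 3: Filling the clusters.}
We treat the useful sets in turn. We play rounds on $E$ for as long as each of its clusters has received at most $(1-\eta)\omega(E)-\gamma p$ vertices in these rounds. No cluster receives more than $(1-\eta)\omega(E)$ vertices in this way. So at least an $\eta$ fraction of every cluster stays unused throughout. By regularity, the unused parts of the clusters of $E$ span density at least $\eps$ in $J$. In some order they therefore form a box, as $\eps/t!\ge\gamma$, and each has size at least $\gamma p$. We name this box.

To choose the shift, let $x\in\mathbb R^E$ record how many vertices each cluster has received in the rounds on $E$, minus the mean of these numbers. The $t$ shifts would change $x$ by vectors that sum to zero, each of norm at most the size of the current set. We pick one whose inner product with $x$ is not positive. Then $\|x\|^2$ is at most the sum of the squared sizes of the sets played on $E$, which is at most $2\gamma p^2$.

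So when we leave $E$, its clusters have received on average at least $(1-\eta)\omega(E)-3\sqrt\gamma\,p$ vertices. In total we use at least
\[
(1-\eta)\big(|B'|-\eta|B|\big)-3tj_0^t\sqrt\gamma\,p\ge|B'|-3\eta|B|
\]
vertices of $B'$. At most $\eta p+6\eta p$ vertices of the completed parts remain unused, as required.
\end{proof}

\subsection{Absorption}
We use the following template of Montgomery \cite[Lemma~10.7]{Mon19}.

\begin{lemma}\label{lem:template}
For all large $m$, there is a bipartite graph of maximum degree at most $100$, with parts $I$ and $R'\cup R''$ where $|I|=3m$ and $|R'|=|R''|=2m$, such that $I$ has a perfect matching to $R'\cup R^*$ for every $m$-set $R^*\subset R''$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:absorber}]
Take the template and delete $m-q$ vertices of $R''$. Identify the rest of $R''$ with $R$, and identify $R'$ with any $2m$ other vertices of $V$. We build a gadget for each $i\in I$ in turn. A vertex is \emph{fresh} if it lies neither in $R\cup R'$ nor in anything built so far. At most $4m+300(N+1)m\le400Nm\le\gamma n$ vertices will ever fail to be fresh.

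Let $u_1,\dots,u_j$ be the neighbours of $i$ in the template, where $1\le j\le100$. Choose $v_1,\dots,v_j\in V$ independently at random. By (N3) and Jensen's inequality, the expected density of the ports $g$ with $gv_1,\dots,gv_j\in\cE$ is at least $\alpha^{100}$. The vertices are distinct and fresh with probability at least $1-101\gamma$. So there is a pin set $\{v_1,\dots,v_j\}$ of fresh vertices. By (N5), we can then choose paths $P_1,\dots,P_j$ one after another, where $P_a$ joins $v_a$ to $u_a$, its edges are pin sets, and it has at most $N$ inner vertices, all fresh.

Let $X_i$ consist of $v_1,\dots,v_j$ and the inner vertices of these paths. Add $\{v_1,\dots,v_j\}$ and all edges of the paths to the list. These are $|X_i|+1$ pin sets. For every $a\in[j]$, they can be represented by the vertices of $X_i\cup\{u_a\}$. Indeed, represent $\{v_1,\dots,v_j\}$ by $v_a$, each edge of $P_a$ by its end nearer to $u_a$, and each edge of any other path $P_{a'}$ by its end nearer to $v_{a'}$.

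Put $X=R\cup R'\cup\bigcup_iX_i$. The list has $3m+\sum_i|X_i|=|X|-q$ members. Given $R_0$, take a perfect matching from $I$ to $R'\cup(R\sm R_0)$, and let each gadget cover the partner of its index.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have determined, up to the constant in the exponent, how the admissible cluster size depends on the number of neighbours in the guest. We finish with three questions that our argument does not settle.

\subsection*{Thresholds}
As in~\cite{LS24}, our degree conditions are expressed in terms of $\delta_d^{\hf}(k,t)$. We have not shown that this always equals the threshold for powers of Hamilton cycles, which is \cite[Conjecture~2.7]{LS24}. The framework enters our proof only through Proposition~\ref{pro:network}. To obtain our theorems at the Hamiltonicity threshold, it would thus be enough to verify (N1)--(N5) there.

\subsection*{Edges instead of neighbours}
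In the guests of Proposition~\ref{pro:sharp}, every vertex lies in $\Theta(D^{k-1})$ edges. Suppose only that every vertex of the guest lies in at most $D'$ edges. Can one allow clusters of size $e^{-O(D')}n$? For graphs this is Theorem~\ref{thm:tradeoff}. For $k\ge3$ we do not know the answer, even for linear guests.

\subsection*{Degenerate guests}
We do not know the true dependence on $\Delta$ in Theorem~\ref{thm:main}. For graphs of bounded arrangeability, linear bandwidth is compatible with maximum degree $\sqrt n/\log n$~\cite{BTW16}. It would be interesting to decide whether something similar holds for bounded degeneracy.

\end{document}
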